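\documentclass[a4paper,10pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{definition}[theorem]{Definition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\CP}{\mathbb{CP}}
\newcommand{\Rc}{\mathring R}
\newcommand{\p}{\partial}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\renewcommand{\div}{\operatorname{div}}

\title{Global stability of gravitational solitons with special holonomy}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that $\R\times T^*\CP^n$, $n\geq2$, with Calabi's hyperk\"ahler metric, and $\R\times T^*S^n$, $n\geq5$, with Stenzel's Calabi--Yau metric, are globally nonlinearly stable solutions of the vacuum Einstein equations. The perturbations need have no symmetry. Hence in every odd spacetime dimension from nine onwards there is a stable gravitational soliton with no flat spatial factor. The proof combines the non-negativity of the Lichnerowicz Laplacian, which comes from a parallel spinor, with a local energy estimate that allows for the trapped null geodesics of the soliton.
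\end{abstract}

\maketitle

\section{Introduction}

Let $(X,k)$ be a complete Ricci-flat Riemannian manifold of dimension $m$. The metric
\begin{equation}
\hat g=-dt^2+k
\end{equation}
on $\R\times X$ is a static, geodesically complete solution of the vacuum Einstein equations, and it has no horizon. Following Bizo\'n, Chmaj, Gibbons and Pope \cite{BCGP}, we call it a gravitational soliton. Non-flat solitons exist only for $m\geq4$. The best known have special holonomy, and these are supersymmetric backgrounds of supergravity.

As stressed in \cite{BCGP}, a soliton can be a long-lived classical object only if it survives small but finite disturbances. Special holonomy rules out exponentially growing linear modes, and the simulations in \cite{BCGP} indicate that several solitons are nonlinearly stable within a symmetry class. To our knowledge, however, nonlinear stability has been proved only when $X$ is the product of a Euclidean space with a compact manifold. In those cases the decay comes from the flat factor. Whether any soliton without such a factor is stable has remained open. We show that the answer is yes.

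To state the result we fix some notation. The connection $\nabla$, the volume form and the norm $\|\cdot\|$ of $L^2(X)$ are those of $k$. Spacetime tensors are measured with $dt^2+k$. On a cotangent bundle, $\rho\geq1$ is a smooth function comparable to one plus the distance from the zero section. An initial data set $(X,\gamma,\kappa)$ is a Riemannian metric and a second fundamental form satisfying the vacuum constraints. The wave gauge is recalled in section \ref{sec:reduced}.

\begin{theorem}\label{thm:main}
Let $(X,k)$ be either
\begin{enumerate}
\item[(i)] $T^*\CP^n$ with the Calabi metric, where $n\geq2$ and $m=4n$, or
\item[(ii)] $T^*S^n$ with the Stenzel metric, where $n\geq5$ and $m=2n$.
\end{enumerate}
Let $N\geq2m+16$ and $\delta>0$. There are $\epsilon_0,C>0$ with the following property. If $(X,\gamma,\kappa)$ is a smooth initial data set with
\begin{equation}\label{eq:small}
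\epsilon:=\sum_{j\leq N+1}\|\rho^j\nabla^j(\gamma-k)\|+\sum_{j\leq N}\|\rho^{j+1}\nabla^j\kappa\|\leq\epsilon_0,
\end{equation}
then there is a smooth vacuum metric $g$ on $\R\times X$, in $\hat g$-wave gauge, which induces these data at $t=0$. For $a+b\leq N-m-7$ it satisfies
\begin{equation}\label{eq:decay}
|\p_t^a\nabla^b(g-\hat g)|\leq C\epsilon\,(\rho+|t|)^{-1}\rho^{-\frac{m-4}2+\delta}.
\end{equation}
Moreover $(\R\times X,g)$ is globally hyperbolic and causally geodesically complete.
\end{theorem}

The theorem covers every odd spacetime dimension from nine onwards, including the eleven-dimensional spacetime $\R\times T^*S^5$. Remark \ref{rem:data} gives an infinite-dimensional family of admissible data. The proof applies to every soliton with $m\geq8$ that satisfies definitions \ref{def:conical} and \ref{def:stable}.

A parallel spinor alone does not give decay. The Eguchi--Hanson metric, which is the first non-flat member of both families, has a square-integrable Einstein deformation $h_0$, and $th_0$ is a growing solution of the linearised equations. We do not treat the Stenzel metrics with $n=3,4$, the Kaluza--Klein monopole, or the particular solitons simulated in \cite{BCGP}.

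Our starting point is the idea of Andersson, Blue, Wyatt and Yau \cite{ABWY}. In wave gauge the linearised Einstein equations read
\begin{equation}
Ph:=(\p_t^2+L)h=0,\qquad L=\nabla^*\nabla-2\Rc,
\end{equation}
where $(\Rc h)_{ij}=R_{ipjq}h^{pq}$. They keep the curvature term inside the energy, where a parallel spinor makes it non-negative. They then take the dimension so large that the nonlinear terms need no special structure. We do the same. Their decay estimate, however, rests on the Lorentz boosts of the flat factor. Our spacetimes have neither boosts nor a scaling symmetry, and the null geodesics tangent to the zero section are trapped.

We replace the boosts by three steps. First, we show that $L$ is strictly positive, in the sense of a Hardy inequality, by transferring the question to differential forms. Second, we combine this positivity with the convexity of the distance spheres about the zero section. This gives a local energy estimate with the loss of one derivative. Third, we apply the approximate scaling field of the conical end to the time integral of a solution, and so gain a factor of $t$. Low derivatives of the perturbation are then integrable in time. At top order only the energy of \cite{ABWY} is needed, and it loses no derivatives.

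\subsection*{Background and Previous Work}
Minkowski space is stable by \cite{CK,LR}. The closest results to ours are the stability of $\R^{1+n}\times K$ for $n\geq9$ and $K$ compact with a parallel spinor \cite{ABWY}, and that of $\R^{1+3}\times S^1$ \cite{HSW}. For solitons without a flat factor there are the numerical studies \cite{BCG,BCGP}. Gautam \cite{Gautam} has recently studied semilinear waves on the Witten bubble, another horizonless vacuum spacetime. For the stability of asymptotically locally Euclidean metrics under Ricci flow see \cite{DK}. Supersymmetric geometries with stable trapping are expected to be nonlinearly unstable \cite{ERS}.

Several of our tools are adapted from the theory of scalar waves. The combination of Morawetz multipliers with a separate treatment of bounded frequencies follows the pattern of \cite{RT,MST}. Quadratic terms are estimated by local energy and rotations, as in \cite{KSS}. A hierarchy of norms that absorbs a derivative loss due to trapping appears in \cite{MS,DHRT}, and the first of these also commutes with an approximate scaling field. Time integrals of solutions are a classical device, used systematically in \cite{AAG}. The convexity of the distance from the zero section in our examples was observed by Tsai and Wang \cite{TW}.

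\subsection*{Outline of Paper}
Section \ref{sec:prelim} sets out the geometric hypotheses, the norms and the gauge. Section \ref{sec:examples} verifies the hypotheses for the Calabi and Stenzel metrics. Section \ref{sec:linear} contains the linear estimates, and section \ref{sec:proof} the nonlinear argument.

\section{Preliminaries}\label{sec:prelim}

\subsection{Parallel spinors and the Lichnerowicz Laplacian}
We regard a symmetric spacetime tensor $(h_{00},h_{0i},h_{ij})$ as a time-dependent section of
\[
E=\R\oplus T^*X\oplus S^2T^*X .
\]
The operator $\Rc$ vanishes on the first two summands. Since $k$ is Ricci flat, $L$ is the Lichnerowicz Laplacian on each summand. Put $Q(u)=\int_X\langle Lu,u\rangle$.

\begin{theorem}[\cite{Wang,DWW}]\label{thm:DWW}
If $X$ is spin and has a nonzero parallel spinor, then $Q(u)\geq0$ for every compactly supported section $u$ of $E$.
\end{theorem}

The cited proof intertwines $L$ with the square of a twisted Dirac operator by a pointwise identity, so $X$ need not be compact. Both families in theorem \ref{thm:main} are simply connected and Ricci-flat K\"ahler, and therefore have parallel spinors.

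\subsection{Conical solitons}
Suppose that a compact connected Lie group $G$ acts isometrically on $X$ with orbit space $[0,\infty)$. Let $Z$ be the orbit over $0$ and $r$ the distance to $Z$. Then $r^2$ is smooth, and $k=dr^2+k_r$ on $X\setminus Z=(0,\infty)\times\Sigma$, where $\Sigma$ is a principal orbit.

\begin{definition}[Convex conical soliton]\label{def:conical}
We call $(X,k)$ convex and conical if the following hold.
\begin{enumerate}
\item[(A1)] There are $c_0\in\R$, $\mu>1$ and a metric $k_\Sigma$ on $\Sigma$ such that, with $\rho=r+c_0$,
\[
(\rho\p_r)^j(\rho^{-2}k_r-k_\Sigma)=O(\rho^{-\mu})\quad\text{as }r\to\infty,\text{ for all }j\geq0.
\]
\item[(A2)] There is $c>0$ such that $\p_rk_r\geq c\,r(1+r^2)^{-1}k_r$ for all $r>0$.
\end{enumerate}
\end{definition}

We modify $\rho$ on a compact set so that it is smooth, $G$-invariant and at least $1$. By (A1), $X$ has bounded geometry and $|\nabla^j\mathrm{Riem}|\lesssim\rho^{-2-j}$. Its asymptotic cone $\mathcal C$ has the metric $d\rho^2+\rho^2k_\Sigma$. We write $\chi_R$ for a radial cutoff at scale $R$, equal to $1$ for $\rho\leq R$ and to $0$ for $\rho\geq2R$.

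Radial parallel transport identifies a section $u$ over $X\setminus Z$ with a map from $(0,\infty)$ to the sections of a fixed homogeneous bundle over $\Sigma$. The volume form is $J(r)\,dr\,d\mu_\Sigma$. With $v=J^{1/2}u$,
\begin{equation}\label{eq:radial}
L=-\p_r^2-\frac{J'}J\p_r+\Lambda(r),\qquad J^{1/2}Lu=-v''+A(r)v,
\end{equation}
where $\Lambda(r)$ is a $G$-invariant, symmetric, elliptic operator on $\Sigma$ and $A=\Lambda+J^{-1/2}(J^{1/2})''$. By (A1),
\begin{equation}\label{eq:asym}
\rho J'/J=m-1+O(\rho^{-\mu}),\qquad \rho^2\Lambda=\Lambda_{\mathcal C}+O(\rho^{-\mu}),
\end{equation}
where $\rho^{-2}\Lambda_{\mathcal C}$ is the corresponding operator for the cone. The last error is a second-order operator on $\Sigma$. Both bounds persist under differentiation along $\Sigma$ and by $\rho\p_r$.

\begin{definition}[Strict stability]\label{def:stable}
We call $(X,k)$ strictly stable if the following hold.
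\begin{enumerate}
\item[(S1)] $Q\geq0$ on compactly supported sections.
\item[(S2)] $\Lambda_{\mathcal C}+\frac14(m-2)^2\geq\nu^2$ for some $\nu>\frac12$.
\item[(S3)] If $Lu=0$ and $\rho^{-1}u\in L^2$, then $u=0$.
\end{enumerate}
\end{definition}

By the sharp Hardy inequality on the half-line, (S2) is equivalent to the inequality $Q(u)\geq\nu^2\|\rho^{-1}u\|^2$ for compactly supported sections on $\mathcal C$. Any $u$ as in (S3) satisfies
\begin{equation}\label{eq:cut}
Q(\chi_Ru)=\int|d\chi_R|^2|u|^2\longrightarrow0\quad\text{as }R\to\infty .
\end{equation}
On $\R\oplus T^*X$ this forces $u$ to be parallel, and so zero. On these summands we also have $\Lambda_{\mathcal C}\geq0$. Thus only symmetric $2$-tensors need to be checked.

By \eqref{eq:asym}, $\rho^2A$ tends to $\Lambda_{\mathcal C}+\frac14(m-2)^2-\frac14$. Under (S2) this limit is strictly positive. By ellipticity there is then $R_0$ such that, for $\rho\geq R_0$,
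\begin{equation}\label{eq:A}
\rho^2\langle Av,v\rangle_{L^2(\Sigma)}\simeq\|v\|_{H^1(\Sigma)}^2\simeq-\rho^3\langle A'v,v\rangle_{L^2(\Sigma)}.
\end{equation}

\begin{lemma}[Decay of zero modes]\label{lem:zero}
Assume (S2). If $Lu=0$ and $\rho^{-1-s}u\in L^2$ for some $s<\nu$, then $\rho^{-1+s'}u\in L^2$ for every $s'<\nu$.
\end{lemma}

\begin{proof}
Choose $\nu'$ with $\max\{s,s',0\}<\nu'<\nu$, and let $y(r)=\|v(r)\|_{L^2(\Sigma)}$. For large $\rho$ we have $A\geq(\nu'^2-\frac14)\rho^{-2}$. Hence $y''\geq(\nu'^2-\frac14)\rho^{-2}y$ wherever $y>0$. This says that $\rho^{\nu'-1/2}y$ is a convex function of $\rho^{2\nu'}$. So either $y\lesssim\rho^{1/2-\nu'}$ or $y\gtrsim\rho^{1/2+\nu'}$ for large $\rho$. The hypothesis excludes the second case, and the first gives the claim.
\end{proof}

\begin{lemma}[Coercivity]\label{lem:coercive}
If $X$ is strictly stable, then $Q(u)\simeq\|\nabla u\|^2+\|\rho^{-1}u\|^2$ for compactly supported $u$.
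\end{lemma}

\begin{proof}
The upper bound follows from the decay of the curvature. For $u$ supported in $\rho\geq R_0$, the lower bound follows from \eqref{eq:radial} and \eqref{eq:A}. Take a radial partition $\zeta_1^2+\zeta_2^2=1$, with $\zeta_1$ compactly supported and $\zeta_2$ supported in $\rho\geq R_0$. Since $Q(u)=\sum Q(\zeta_iu)-\sum\||d\zeta_i|u\|^2$, there is a compact set $B$ with
\[
\|\nabla u\|^2+\|\rho^{-1}u\|^2\lesssim Q(u)+\|u\|_{L^2(B)}^2 .
\]
Suppose that $u_j$ makes the left side equal to $1$ while $Q(u_j)\to0$. A subsequence converges weakly, and strongly in $L^2(B)$, to some $u\neq0$ with $\rho^{-1}u\in L^2$. By (S1) and the Cauchy--Schwarz inequality for $Q$, we have $Lu_j\to0$ as distributions. Thus $Lu=0$, contrary to (S3).
\end{proof}

\subsection{Vector fields and norms}
Let $\Omega$ denote the Lie derivatives along a basis of the Killing fields generating $G$, and $\Omega^l$ the collection of their $l$-fold products. They commute with $\p_t$, $\nabla$, $L$ and multiplication by $\rho$. Define the pointwise quantities
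\begin{gather*}
[u]=|\p_tu|+|\nabla u|+\rho^{-1}|u|,\\
|u|_j=\sum_{a+b+l\leq j}|\p_t^a\nabla^b\Omega^lu|,\qquad
[u]_j=\sum_{a+b+l\leq j}[\p_t^a\nabla^b\Omega^lu].
\end{gather*}
By lemma \ref{lem:coercive}, the conserved energy $\|\p_tu\|^2+Q(u)$ of a solution of $Pu=0$ is comparable to $\|[u]\|^2$.

\begin{lemma}[Elliptic and Sobolev estimates]\label{lem:elliptic}
For $s\in\R$ and $j\geq0$,
\begin{gather}
\sum_{b\leq2j}\|\rho^s\nabla^bu\|\lesssim\sum_{i\leq j}\|\rho^sL^iu\|,\label{eq:ell1}\\
\|\rho^s\nabla^{j+2}u\|\lesssim\sum_{b\leq j}\|\rho^s\nabla^bLu\|+\|\rho^s\nabla u\|+\|\rho^{s-1}u\|,\label{eq:ell2}\\
\sup_X\rho^{s+\frac{m-1}2}|u|_j\lesssim\|\rho^s|u|_{j+m}\|.\label{eq:sob}
\end{gather}
\end{lemma}

\begin{proof}
Interior elliptic estimates hold uniformly on unit balls. Applying them to $u$, and summing with the weight $\rho^{2s}$, gives \eqref{eq:ell1}. Applying them to $\nabla u$, which satisfies
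\[
\nabla^*\nabla(\nabla u)=\nabla Lu+\mathrm{Riem}*\nabla u+\nabla\mathrm{Riem}*u,
\]
gives \eqref{eq:ell2} by induction on $j$.

On a compact set, \eqref{eq:sob} is the usual Sobolev inequality. Elsewhere, apply the embedding $W^{m,1}\subset L^\infty$ on $[r,r+1]\times\Sigma$ to the function $|\p_t^a\nabla^b\Omega^lu|^2$. The Killing fields span $T\Sigma$, and $J\simeq\rho^{m-1}$, so \eqref{eq:sob} follows.
\end{proof}

\subsection{The reduced Einstein equations}\label{sec:reduced}
Let $\hat\nabla=(\p_t,\nabla)$ be the connection of $\hat g$ and put $h=g-\hat g$. The $\hat g$-wave gauge is the condition
\begin{equation}\label{eq:gauge}
g^{\alpha\beta}\big(\hat\nabla_\alpha h_{\beta\lambda}-\tfrac12\hat\nabla_\lambda h_{\alpha\beta}\big)=0 .
\end{equation}
In this gauge the vacuum equations take the form (see \cite{ABWY})
\begin{equation}\label{eq:reduced}
g^{\alpha\beta}\hat\nabla_\alpha\hat\nabla_\beta h+2\Rc h=\mathcal N_1(h)(\hat\nabla h,\hat\nabla h)+\mathcal N_2(h)(\mathrm{Riem},h,h).
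\end{equation}
Here $\mathcal N_1$ and $\mathcal N_2$ are contractions formed from $g$, $\hat g$ and their inverses. We also write \eqref{eq:reduced} as $Ph=F$, with
\[
F=(g^{\alpha\beta}-\hat g^{\alpha\beta})\hat\nabla_\alpha\hat\nabla_\beta h-\mathcal N_1-\mathcal N_2 .
\]
If the data of a solution of \eqref{eq:reduced} satisfy the constraints and \eqref{eq:gauge}, then \eqref{eq:gauge} holds throughout their domain of dependence, and $g$ is a vacuum metric there \cite{CB}.

\section{The Calabi and Stenzel metrics}\label{sec:examples}

The Lichnerowicz Laplacian commutes with parallel maps between tensor bundles, and on forms it is the Hodge Laplacian; see \cite{Besse}. In particular, if $I$ is a parallel complex structure, then $h\mapsto h(I\cdot,\cdot)$ carries $L$ on $I$-Hermitian symmetric tensors to the Hodge Laplacian on $2$-forms. The parallel structures of $X$ pass to $\mathcal C$, so the same holds on the cone. We use the following inequality, which goes back to Donnelly and Xavier \cite{DX}. Our convention on functions is $\Delta=-\nabla^*\nabla$.

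\begin{lemma}\label{lem:forms}
Let $\psi$ be a smooth function and $\lambda_1,\lambda_2$ the two largest eigenvalues of its Hessian. Every compactly supported $2$-form $\omega$ satisfies
\begin{equation}\label{eq:DX}
\int\big(\tfrac12\Delta\psi-\lambda_1-\lambda_2\big)|\omega|^2\leq\big(\|d\omega\|^2+\|d^*\omega\|^2\big)^{1/2}\,\||d\psi|\,\omega\| .
\end{equation}
On a cone of dimension $m>6$, it follows that $\|d\omega\|^2+\|d^*\omega\|^2\geq(\frac m2-3)^2\|\rho^{-1}\omega\|^2$.
\end{lemma}

\begin{proof}
Let $V=\nabla\psi$. The Lie derivative $\mathcal L_V\omega$ is $\nabla_V\omega$ plus the action of the Hessian as a derivation. So $-\int\langle\mathcal L_V\omega,\omega\rangle$ is at least the left side of \eqref{eq:DX}. By Cartan's formula,
\[
\int\langle\mathcal L_V\omega,\omega\rangle=\int\langle d\omega,d\psi\wedge\omega\rangle+\langle d^*\omega,\iota_V\omega\rangle .
\]
Since $|d\psi\wedge\omega|^2+|\iota_V\omega|^2=|d\psi|^2|\omega|^2$, this proves \eqref{eq:DX}. On a cone take $\psi=\log\rho$. Its Hessian has the eigenvalue $-\rho^{-2}$ once and $\rho^{-2}$ with multiplicity $m-1$.
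\end{proof}

\begin{proposition}\label{prop:Calabi}
For $n\geq2$, the Calabi metric is convex, conical and strictly stable.
\end{proposition}

\begin{proof}
Here $G=SU(n+1)$. With $x\geq1$ and $q=x^{-2}$, the metric is \cite{Calabi,CGLP1}
\[
k=\frac{dx^2}{1-q^2}+x^2\big((1-q^2)k_1+k_2+(1+q)k_3+(1-q)k_4\big).
\]
The $k_i$ are fixed invariant metrics on complementary subbundles of $T\Sigma$, of ranks $1$, $2$, $2n-2$ and $2n-2$. For a suitable $c_0$ we have $\rho=x+O(x^{-3})$, which gives (A1) with $\mu=2$. The principal curvatures of the orbits are $x^{-1}(1-q^2)^{-1/2}$ times
\begin{equation}\label{eq:list}
1+q^2,\qquad1-q^2,\qquad1-q,\qquad1+q,
\end{equation}
with the same multiplicities. The smallest is $x^{-1}((1-q)/(1+q))^{1/2}$, which is comparable to $r/(1+r^2)$. This is (A2). Theorem \ref{thm:DWW} gives (S1).

Let $I_1,I_2,I_3$ be the parallel complex structures. The involutions $h\mapsto h(I_j\cdot,I_j\cdot)$ commute, and their product is the identity. Each joint eigenbundle in $S^2T^*X$ is therefore Hermitian for at least one $I_j$. So it suffices to check (S2) and (S3) for $2$-forms. Lemma \ref{lem:forms} gives (S2) with $\nu=2n-3\geq1$.

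For (S3) take $\psi=\log x$, which is smooth on $X$ and has $|d\psi|\lesssim\rho^{-1}$. The eigenvalues of its Hessian are $x^{-2}$ times the numbers \eqref{eq:list} and, in the radial direction, $x^{-2}(3q^2-1)$. The largest is $x^{-2}(1+q)$, and $\Delta\psi=x^{-2}(4n-2+2q^2)$. Hence
\[
\tfrac12\Delta\psi-\lambda_1-\lambda_2=x^{-2}\big(2n-4+(1-q)^2\big),
\]
which is positive off $Z$. Let $\omega$ be harmonic with $\rho^{-1}\omega\in L^2$. Applying \eqref{eq:DX} to $\chi_R\omega$, and using \eqref{eq:cut}, shows that $\omega=0$.
\end{proof}

\begin{proposition}\label{prop:Stenzel}
For $n\geq5$, the Stenzel metric is convex, conical and strictly stable.
\end{proposition}

\begin{proof}
\emph{Conditions (A1), (A2) and (S1).} Here $G=SO(n+1)$. Define $w(s)$ by $w^n=n\int_0^s\sinh^{n-1}$. The metric is \cite{Stenzel,CGLP2}
\[
k=w'(ds^2+k_1)+w\big(\coth(s/2)\,k_2+\tanh(s/2)\,k_3\big),
\]
with fixed $k_i$ of ranks $1$, $n-1$ and $n-1$. As $s\to\infty$, both $w$ and $w'$ are constant multiples of $e^{(n-1)s/n}(1+O(e^{-2s}))$. This gives (A1) with $\mu=2n/(n-1)$.

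Put $p=w'/w=\sinh^{n-1}s/w^n$. The logarithmic $s$-derivatives of the three coefficients of $k_r$ are
\[
(n-1)(\coth s-p),\qquad p-1/\sinh s,\qquad p+1/\sinh s .
\]
They are positive, because comparing derivatives gives $\sinh^ns/\cosh s<w^n<\sinh^ns$. As $s\to0$ we have $r\sim s$ and
\[
\coth s-p\sim\frac s{n+2},\qquad p-\frac1{\sinh s}\sim\frac{ns}{2(n+2)} .
\]
Together with (A1), this gives (A2). Theorem \ref{thm:DWW} gives (S1).

\emph{Condition (S2).} We show that it holds with $\nu=\sqrt2$. On Hermitian tensors, lemma \ref{lem:forms} gives the constant $n-3\geq2$. The anti-Hermitian tensors are the real parts of complex-bilinear symmetric forms $\zeta\in S^{2,0}$, and we now treat these.

The cone is $\{z\cdot z=0\}\subset\mathbb C^{n+1}$. Its link $\Sigma$ is a Sasaki--Einstein circle bundle over the quadric in $\CP^n$, whose metric is normalised by $\mathrm{Ric}=2n$. Along $\Sigma$, the tangent space of $\mathcal C$ is the sum of the horizontal space $\mathcal H$ and the vertical span of $\p_\rho$ and $I\p_\rho$. The curvature of $\mathcal C$ vanishes if any argument is vertical. On $\mathcal H$ it is the curvature of the quadric minus the tensor of constant holomorphic curvature $4$ \cite{BG}.

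Let $T$ be the invariant unit section of $S^{2,0}$ proportional to $dz\cdot dz$. It is horizontal, and it spans the same line as the second fundamental form of the quadric. For constant holomorphic curvature $4$, the operator $\Rc$ equals $-4$ on $S^{2,0}$. The metric induced on the quadric from such a $\CP^n$ has $\mathrm{Ric}=2(n-1)$. By the Gauss equation, the curvature of $\mathcal C$ therefore acts on horizontal forms orthogonal to $T$ by
\[
\Rc=-\frac{4n}{n-1}+4=-\frac4{n-1}.
\]
The trace of $\Rc$ on $S^{2,0}$ is a multiple of the scalar curvature, and so vanishes. The horizontal forms have dimension $n(n-1)/2$, whence
\begin{equation}\label{eq:RT}
\Rc T=\Big(2n-\frac4{n-1}\Big)T,\qquad\Rc\leq0\ \text{ on }T^\perp .
\end{equation}

Let $e_i$ be a real orthonormal frame of $\mathcal H$ and put $T_i=\nabla_{e_i}T$. The isotropy group $SO(n-1)$ has no invariant tensors of rank $1$ or $3$ on $\mathcal H$. So $T_i$ has no purely horizontal part, and $T_i\perp T$. From $\nabla_{e_i}\p_\rho=e_i$ we get
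\[
T_i(\p_\rho,\cdot)=-T(e_i,\cdot),\qquad T_i(I\p_\rho,\cdot)=-T(Ie_i,\cdot),
\]
so that $\sum|T_i|^2=4$. The horizontal Laplacian $\Delta_{\mathcal H}T$ is invariant, and its value on $(\p_\rho,\p_\rho)$ is $2\sum T(e_i,e_i)=0$. It is therefore a multiple of $T$. Integration by parts gives $\Delta_{\mathcal H}T=-4T$.

Write $\zeta=\varphi T+\zeta^\perp$, and define a horizontal $1$-form by $\beta(e_i)=\langle\zeta,T_i\rangle$. Then $|\beta|^2\leq4|\zeta^\perp|^2$, and
\[
\langle\nabla_{e_i}\zeta,T\rangle=e_i\varphi-\beta(e_i),\qquad\sum\langle\nabla_{e_i}\zeta,T_i\rangle=\div\beta+4\varphi .
\]
The tensors $e^i\otimes T$ and $\frac12\sum e^j\otimes T_j$ are orthonormal. Bessel's inequality and an integration by parts give
\begin{align*}
\int_\Sigma\sum|\nabla_{e_i}\zeta|^2&\geq\int_\Sigma|d_{\mathcal H}\varphi-\beta|^2+\tfrac14|\div\beta+4\varphi|^2\\
&\geq\int_\Sigma|d_{\mathcal H}\varphi|^2-4\Re\langle d_{\mathcal H}\varphi,\beta\rangle+|\beta|^2+4|\varphi|^2\\
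&\geq\int_\Sigma4|\varphi|^2-12|\zeta^\perp|^2 .
\end{align*}
With \eqref{eq:RT}, this shows that on $S^{2,0}$
\[
\Lambda_{\mathcal C}+(n-1)^2\geq\min\Big\{(n-1)(n-5)+\frac8{n-1},\ (n-1)^2-12\Big\}\geq2 .
\]

\emph{Condition (S3).} Since $\nu>1$, lemma \ref{lem:zero} shows that a zero mode as in (S3) lies in $L^2$. Its Hermitian part is an $L^2$ harmonic $2$-form. Contraction with the parallel holomorphic volume form turns its anti-Hermitian part into an $L^2$ harmonic $(n-1,1)$-form.

On a manifold quasi-isometric to one with a conical end, the space of $L^2$ harmonic $j$-forms is isomorphic to $H^j_c(X)$ for $j<m/2$, and to the image of $H^j_c(X)\to H^j(X)$ for $j=m/2$ \cite[Theorem 1A]{HHM}. Here $H^2_c(X)=0$, so the Hermitian part vanishes. Also $\dim H^n_c(X)=1$. A nonzero $(n-1,1)$-form is linearly independent of its conjugate, so the anti-Hermitian part vanishes too.
\end{proof}

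\section{Energy integrals and local decay}\label{sec:linear}

From now on $(X,k)$ is convex, conical and strictly stable, and $\sigma$ is fixed with
\begin{equation}\label{eq:sigma}
\tfrac12<\sigma<\min\{\nu,\mu/2,3/4\}.
\end{equation}

\subsection{The resolvent estimate}
For $\tau\in\mathbb C$ with $\eta=\Im\tau\in(0,1]$, put
\begin{gather*}
W=\rho^{-2\sigma}+\eta,\qquad e_\tau(u)=|\tau|^2|u|^2+|\nabla u|^2+\rho^{-2}|u|^2,\\
\|u\|_\tau^2=\int We_\tau(u),\qquad\|f\|_*^2=\int W^{-1}|f|^2 .
\end{gather*}
In this subsection sections are complex, $(\cdot,\cdot)$ is the $L^2$ inner product, and $\langle\tau\rangle=1+|\tau|$.

\begin{proposition}\label{prop:resolvent}
Uniformly in $\tau$, every $u\in H^2(X)$ satisfies $\|u\|_\tau\lesssim\langle\tau\rangle\,\|(L-\tau^2)u\|_*$.
\end{proposition}

\begin{proof}
By density we may take $u$ smooth with compact support. Put $f=(L-\tau^2)u$.

\emph{Step 1: three identities.} We have $\Im(\bar\tau(f,u))=-\eta(Q(u)+|\tau|^2\|u\|^2)$. By lemma \ref{lem:coercive},
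\begin{equation}\label{eq:en}
\eta\int e_\tau(u)\lesssim\|f\|_*\|u\|_\tau .
\end{equation}
For a real smooth function $\psi$,
\begin{equation}\label{eq:lag}
\Re(f,\psi u)=\int\psi\big(|\nabla u|^2-2\langle\Rc u,u\rangle-\Re(\tau^2)|u|^2\big)-\tfrac12(\Delta\psi)|u|^2 .
\end{equation}
Next let $V=\phi(r)\p_r$ be a smooth bounded vector field with $\div V=O(\rho^{-1})$. Put $M=\nabla_V+\frac12\div V$ and
\[
\mathcal B_\phi(u)=\Re(Lu,Mu)=\tfrac12([L,M]u,u).
\]
Since $M$ is skew-adjoint, $(u,Mu)$ is imaginary. So $|\Re(\tau^2(u,Mu))|\leq2\eta|\tau|\,\|u\|\,\|Mu\|$. As $|Mu|^2\lesssim e_\tau(u)$, inequality \eqref{eq:en} gives
\begin{equation}\label{eq:upper}
|\mathcal B_\phi(u)|\leq C_\phi\|f\|_*\|u\|_\tau .
\end{equation}
If $u$ or $\phi$ is supported away from $Z$, then \eqref{eq:radial} and integration by parts give
\begin{equation}\label{eq:Bv}
\mathcal B_\phi(u)=\int\!\!\int_\Sigma\phi'|v'|^2-\tfrac14\phi'''|v|^2-\tfrac12\phi\langle A'v,v\rangle\,d\mu_\Sigma\,dr .
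\end{equation}

\emph{Step 2: a Morawetz estimate.} Choose $\phi$ with $\phi'>0$, equal to $r$ near $0$ and to a positive constant minus $\rho^{1-2\sigma}$ for large $r$. Then $\phi'''=o(\rho^{-3})$. After increasing $R_0$, \eqref{eq:A} and \eqref{eq:Bv} show that, for $u$ supported in $\rho\geq R_0$,
\[
\mathcal B_\phi(u)\gtrsim\int\rho^{-2\sigma}\big(|\nabla u|^2+\rho^{-2}|u|^2\big).
\]
For $u$ supported in a fixed compact set, integration by parts gives instead
\[
\mathcal B_\phi(u)=\int\nabla^iV^j\,\Re\langle\nabla_iu,\nabla_ju\rangle+O\big(r|\nabla u||u|+|u|^2\big).
\]
The first error comes from commuting $\nabla$ with $\nabla_V$, and it carries the factor $|V|\lesssim r$. On such a set (A2) gives $\nabla V=\phi'dr^2+\frac12\phi\,\p_rk_r\gtrsim dr^2+r^2k$. The integrand is thus at least $c(|\nabla_ru|^2+r^2|\nabla u|^2)-C|u|^2$.

Take a partition $\zeta_1^2+\zeta_2^2=1$ as in lemma \ref{lem:coercive}. Since $[L,M]$ has order two, the difference $\mathcal B_\phi(u)-\sum\mathcal B_\phi(\zeta_iu)$ is a compactly supported form of order zero. Put $\theta=r(1+r^2)^{-1/2}$. For some compact set $B\supset\{r\leq2\}$, the two lower bounds and \eqref{eq:upper} give
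\[
\int\rho^{-2\sigma}\big(|\nabla_ru|^2+\theta^2|\nabla u|^2+\rho^{-2}|u|^2\big)\lesssim\|f\|_*\|u\|_\tau+\|u\|_{L^2(B)}^2 .
\]
Now use \eqref{eq:lag} with $\psi=\theta^2\rho^{-2\sigma}$. We have $\psi\leq\rho^{-1}$ and $|\Delta\psi|\lesssim\rho^{-2-2\sigma}$. Also $|\tau|^2=\Re(\tau^2)+2\eta^2$, and $\eta^2\psi|u|^2\leq\eta\,e_\tau(u)$. Together with \eqref{eq:en}, this yields
\begin{equation}\label{eq:I}
\mathcal I:=\int\rho^{-2\sigma}\big(|\nabla_ru|^2+\theta^2e_\tau(u)\big)+\eta\int e_\tau(u)\lesssim\|f\|_*\|u\|_\tau+\|u\|_{L^2(B)}^2 .
\end{equation}

\emph{Step 3: high frequencies.} By (A2), $\div(r\p_r)\geq1$. Let $\chi$ be a radial cutoff equal to $1$ on $B$, with support $B'$. Then
\[
\|\chi u\|^2\leq-\int r\p_r(\chi^2|u|^2)\lesssim\|\theta u\|_{L^2(B')}\big(\|\nabla_ru\|_{L^2(B')}+\|\theta u\|_{L^2(B')}\big).
\]
Since $\|\theta u\|_{L^2(B')}\lesssim\langle\tau\rangle^{-1}\mathcal I^{1/2}$, we obtain
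\begin{equation}\label{eq:unc}
\langle\tau\rangle\|u\|_{L^2(B)}^2\lesssim\mathcal I .
\end{equation}
Identity \eqref{eq:lag}, with $\psi$ a cutoff supported in $B$, bounds $\int_{r\leq1}e_\tau(u)$ by a multiple of $\langle\tau\rangle^2\|u\|^2_{L^2(B)}+\|f\|_*\|u\|_\tau$. Hence
\begin{equation}\label{eq:full}
\|u\|_\tau^2\lesssim\langle\tau\rangle\,\mathcal I+\|f\|_*\|u\|_\tau .
\end{equation}
If $|\tau|$ exceeds a fixed $\tau_1$, then \eqref{eq:unc} absorbs the last term of \eqref{eq:I}. The proposition then follows from \eqref{eq:full}.

\emph{Step 4: bounded frequencies.} Suppose that the estimate fails for $|\tau|\leq\tau_1$. Then there are $\tau_j\to\tau$ and $u_j$ with $\|u_j\|_{\tau_j}=1$ and $\|f_j\|_*\to0$. In particular $f_j\to0$ in $L^2$. By \eqref{eq:I} and \eqref{eq:full}, $\|u_j\|_{L^2(B)}$ stays away from zero. By elliptic regularity, a subsequence converges in $H^1_{\mathrm{loc}}$ to a smooth $u\neq0$ with
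\[
(L-\tau^2)u=0,\qquad\int\rho^{-2\sigma}e_\tau(u)<\infty .
\]
By \eqref{eq:en}, $\tau$ is real. If $\tau=0$, then $\rho^{-1-\sigma}u\in L^2$. Since $\sigma<\nu$, lemma \ref{lem:zero} and (S3) give $u=0$, a contradiction.

Let $\tau\neq0$, so that $\rho^{-\sigma}u\in L^2$. Take $\phi_R=\phi_1(\rho/R)$, where $\phi_1$ increases from $0$ to $1$ on $[1,2]$ and $R$ is large. By \eqref{eq:upper}, $\mathcal B_{\phi_R}(u_j)\to0$ as $j\to\infty$. The last term in \eqref{eq:Bv} is non-negative by \eqref{eq:A}, and the other two have compact support. Passing to the limit in $j$ gives
\begin{equation}\label{eq:tail}
\int\!\!\int_\Sigma\phi_R'|v'|^2\leq\tfrac14\int\!\!\int_\Sigma|\phi_R'''|\,|v|^2\lesssim R^{2\sigma-3}\longrightarrow0\quad\text{as }R\to\infty .
\end{equation}
Decompose $v$ into $G$-isotypic components. As $G$ is transitive on $\Sigma$, each component takes values in a finite-dimensional space. It solves $v''+\tau^2v=Av$ there, with $A=O(\rho^{-2})$ integrable. So it equals $a\cos\tau r+b\sin\tau r+o(1)$ in $C^1$, and it vanishes identically if $a=b=0$. Its contribution to the left side of \eqref{eq:tail} tends to $\frac12\tau^2(|a|^2+|b|^2)$. Hence every component vanishes, which again contradicts $u\neq0$.
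\end{proof}

\subsection{Local energy decay}

\begin{lemma}\label{lem:LE}
Let $u$ be smooth on $\R\times X$, with compact support on bounded time intervals, and let $Pu=f$. Then
\[
\|\rho^{-\sigma}[u]\|_{L^2(t\geq0)}\lesssim\sum_{a\leq1}\Big(\|[\p_t^au](0)\|+\|\rho^\sigma\p_t^af\|_{L^2(t\geq-1)}\Big).
\]
\end{lemma}

\begin{proof}
Suppose first that $\tilde u$ vanishes for large negative $t$ and that $P\tilde u=\tilde f\in H^1(\R;L^2)$. The Fourier--Laplace transform on the line $\Im\tau=\eta$, Plancherel's theorem and proposition \ref{prop:resolvent} give
\begin{equation}\label{eq:plan}
\iint e^{-2\eta t}\rho^{-2\sigma}[\tilde u]^2\lesssim\iint e^{-2\eta t}W^{-1}\big(|\tilde f|^2+|\p_t\tilde f|^2\big).
\end{equation}
Let $\vartheta(t)$ be smooth, equal to $0$ for $t\leq-1$ and to $1$ for $t\geq0$. Let $u'$ be the forward solution of $Pu'=\vartheta f$. Using $W^{-1}\leq\rho^{2\sigma}$ in \eqref{eq:plan} and letting $\eta\to0$ bounds $\|\rho^{-\sigma}[u']\|_{L^2}$ as required. The energy inequality on $[-1,0]$ bounds $\|[\p_t^au'](0)\|$ for $a\leq1$ in the same way. Since $P(u-u')=0$ for $t\geq0$, it remains to treat $f=0$.

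In that case put $\mathcal D=\|[u](0)\|+\|[\p_tu](0)\|$, and apply \eqref{eq:plan} to $\tilde u=\vartheta(\eta t)u$. The source
\[
\tilde f=2\eta\vartheta'\p_tu+\eta^2\vartheta''u
\]
is supported in a time interval of length $\eta^{-1}$ on which $e^{-2\eta t}\lesssim1$. Conservation of energy gives $\|u(t)\|\lesssim\|u(0)\|+|t|\mathcal D$. So $\|\tilde f\|+\|\p_t\tilde f\|\lesssim\eta\mathcal D+\eta^2\|u(0)\|$. As $W^{-1}\leq\eta^{-1}$, the right side of \eqref{eq:plan} is at most a multiple of $\mathcal D^2+\eta^2\|u(0)\|^2$. Now let $\eta\to0$.
\end{proof}

\subsection{Gaining a power of time}
Below, $L^pL^q$ denotes $L^p([0,T];L^q(X))$, and the constants do not depend on $T$.

\begin{proposition}\label{prop:linear}
A finite-energy solution of $Pu=f$ on $[0,T]\times X$ satisfies
\begin{align}
\|\rho^{-\sigma}[u]\|_{L^2L^2}&\lesssim\|[u]_1(0)\|+\||f|_1\|_{L^1L^2},\label{eq:L1}\\
\|(\rho+t)\rho^{-1-\sigma}u\|_{L^2L^2}&\lesssim\|\rho\,[u]_2(0)\|+\|(\rho+t)|f|_2\|_{L^1L^2}.\label{eq:L2}
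\end{align}
\end{proposition}

\begin{proof}
It suffices to prove, for $Pu=0$ with smooth compactly supported data $(u_0,u_1)$, that
\begin{equation}\label{eq:hom}
\|\rho^{-\sigma}[u]\|_{L^2(t\geq0)}\lesssim\|D_1\|,\qquad
\|(\rho+t)\rho^{-1-\sigma}u\|_{L^2(t\geq0)}\lesssim\|\rho D_2\|,
\end{equation}
where $D_j=\rho^{-1}|u_0|+\sum_{b\leq j}(|\nabla^{b+1}u_0|+|\nabla^bu_1|)$. Indeed, these bounds extend to general data by density. Duhamel's formula and Minkowski's inequality then give \eqref{eq:L1}. They also give \eqref{eq:L2}: for the wave launched at time $t'$, write $\rho+t=(\rho+t-t')+t'$ and use both bounds in \eqref{eq:hom}.

The first bound in \eqref{eq:hom} is lemma \ref{lem:LE}. For the second, let $Y$ be a smooth vector field equal to $\rho\p_r$ for large $r$, and put $S=t\p_t+\nabla_Y$. Then $[P,S]=2P+\mathcal R$, where $\mathcal R$ is a time-independent spatial operator of order two. For large $r$, \eqref{eq:radial} gives
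\[
\mathcal R=(\rho J'/J)'\,\p_r-\rho^{-1}(\rho^2\Lambda)' .
\]
By \eqref{eq:asym}, on all of $X$,
\begin{equation}\label{eq:R}
|\mathcal Rw|\lesssim\rho^{-\mu}\big(|\nabla^2w|+[w]\big).
\end{equation}

Let $w$ solve $Pw=0$ with smooth compactly supported data, so that $PSw=\mathcal Rw$. We use \eqref{eq:R}, the inequality $\mu>2\sigma$, the estimate \eqref{eq:ell2} with $Lw=-\p_t^2w$, and lemma \ref{lem:LE} started at $t=-1$. These give
\[
\sum_{a\leq1}\|\rho^\sigma\p_t^a\mathcal Rw\|_{L^2(t\geq-1)}\lesssim\sum_{a\leq2}\|\rho^{-\sigma}[\p_t^aw]\|_{L^2(t\geq-1)}\lesssim\sum_{a\leq3}\|[\p_t^aw](0)\| .
\]
We may therefore apply lemma \ref{lem:LE} to $Sw$. Since $t\p_tw=Sw-\nabla_Yw$,
\[
(\rho+t)\rho^{-1-\sigma}|\p_tw|\lesssim\rho^{-\sigma}\big([Sw]+[w]\big).
\]
Suppose that $w$ has data $(w_0,u_0)$, and put $u_1=-Lw_0$. Then $u=\p_tw$ has data $(u_0,u_1)$. At $t=0$,
\[
Sw=\nabla_Yw_0,\qquad\p_tSw=u_0+\nabla_Yu_0,\qquad\p_t^2Sw=2u_1+\nabla_Yu_1 .
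\]
Altogether,
\begin{equation}\label{eq:w}
\|(\rho+t)\rho^{-1-\sigma}u\|_{L^2(t\geq0)}\lesssim\|\rho D_2\|+\sum_{j\leq2}\|\rho^{j-1}\nabla^jw_0\| .
\end{equation}

Now let $(u_0,u_1)$ be any smooth compactly supported data. By lemma \ref{lem:coercive} and the Lax--Milgram theorem, there is $w_0$ with $Lw_0=-u_1$ and $\|\nabla w_0\|+\|\rho^{-1}w_0\|\lesssim\|\rho u_1\|$. Interior estimates on rescaled dyadic annuli give $\|\rho\nabla^2w_0\|\lesssim\|\rho u_1\|$. They also show that $\rho^{j-1}\nabla^jw_0\in L^2$ for every $j$. Consequently $\rho\nabla^b[L,\chi_R]w_0\to0$ in $L^2$ for every $b$. Apply \eqref{eq:w} to the data $(\chi_Rw_0,u_0)$ and let $R\to\infty$. Finite speed of propagation and Fatou's lemma give the second bound in \eqref{eq:hom}.
\end{proof}

\section{Proof of stability}\label{sec:proof}

\subsection{Stability for the reduced Einstein equations}

\begin{theorem}\label{thm:reduced}
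Let $(X,k)$ be convex, conical and strictly stable, with $m\geq8$. Let $N\geq2m+16$, and let $\sigma$ satisfy \eqref{eq:sigma}. Suppose that $(h_0,h_1)$ are smooth and that
\begin{equation}\label{eq:data}
\sum_{b+l\leq N}\Big(\|\nabla^b\Omega^lh_0\|+\|\rho\nabla^{b+1}\Omega^lh_0\|+\|\rho\nabla^b\Omega^lh_1\|\Big)\leq\epsilon .
\end{equation}
If $\epsilon$ is sufficiently small, then \eqref{eq:reduced} has a smooth solution on $[0,\infty)\times X$ with $(h,\p_th)=(h_0,h_1)$ at $t=0$. It satisfies
\begin{equation}\label{eq:concl}
(\rho+t)\rho^{\frac{m-3}2-\sigma}|h|_{N-m-7}\lesssim\epsilon,\qquad\int_0^\infty\sup_X|\hat\nabla h|\,dt\lesssim\epsilon .
\end{equation}
\end{theorem}

\begin{proof}
The manifold $X$ has bounded geometry, and the operators $\Omega$ commute with $P$. The standard energy method therefore gives local existence in the space defined by \eqref{eq:data} without the factors of $\rho$. The solution is smooth, and it continues as long as that norm stays bounded and $|h|$ stays small. Solving \eqref{eq:reduced} for $\p_t^2h$ and differentiating repeatedly gives, with \eqref{eq:sob},
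\begin{equation}\label{eq:init}
\|\rho\,[h]_N(0)\|\lesssim\epsilon .
\end{equation}

For $T$ in the interval of existence define
\[
\mathcal X(T)=\|[h]_N\|_{L^\infty L^2}+\|\rho^{-\sigma}[h]_{N-2}\|_{L^2L^2}+\|(\rho+t)\rho^{-1-\sigma}|h|_{N-6}\|_{L^2L^2}.
\]
The norms $\|\Omega^lh(t)\|$ are controlled by integrating $\p_t\Omega^lh$ in time. Hence $\mathcal X(T)$ is finite and continuous, and a bound on it allows the solution to be continued. We show that
\begin{equation}\label{eq:boot}
\mathcal X\lesssim\epsilon+\mathcal X^{3/2}
\end{equation}
whenever $\mathcal X$ is below a fixed small constant.

\emph{Low derivatives.} Put $K=\lfloor N/2\rfloor+2$, so that $K+m\leq N-6$. Since $m\geq8$ and $\sigma<3/4$, we have $\frac{m-1}2\geq2+2\sigma$. Applying \eqref{eq:sob} to the first and third terms of $\mathcal X$ gives
\begin{equation}\label{eq:low}
\|\rho|h|_K\|_{L^\infty L^\infty}+\|(\rho+t)\rho^{1+\sigma}|h|_K\|_{L^2L^\infty}\lesssim\mathcal X .
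\end{equation}
As $(1+t)^{-1}\in L^2(0,\infty)$, it follows that
\begin{equation}\label{eq:int}
\|\rho|h|_K\|_{L^1L^\infty}\lesssim\mathcal X .
\end{equation}

Every term in $F$ is at least quadratic in $h$ and contains at most two derivatives in total. Apply at most $j\leq N-1$ of the operators $\p_t,\nabla,\Omega$. In each resulting product, all factors but one have order at most $K$. The remaining factor is bounded by $[h]_{j+1}$ if it contains a $\p_t$ or a $\nabla$, and by $\rho[h]_{j+1}$ otherwise. Thus
\begin{equation}\label{eq:F}
|F|_j\lesssim\rho|h|_K\,[h]_{j+1},\qquad j\leq N-1 .
\end{equation}

\emph{Spatial derivatives.} Insert $Lh=F-\p_t^2h$ in \eqref{eq:ell2}, and use induction on the number of spatial derivatives. For $j\leq N$ and $s\in\{0,-\sigma\}$ this gives, at each time,
\[
\|\rho^s[h]_j\|\lesssim\sum_{a+l\leq j}\|\rho^s[\p_t^a\Omega^lh]\|+\|\rho^s|F|_{j-1}\| .
\]
By \eqref{eq:F} and \eqref{eq:low}, the last term can be absorbed. So
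\begin{equation}\label{eq:recover}
\|\rho^s[h]_j\|\lesssim\sum_{a+l\leq j}\|\rho^s[\p_t^a\Omega^lh]\| .
\end{equation}

\emph{The first term of $\mathcal X$.} Let $u=\p_t^a\Omega^lh$ with $a+l\leq N$. These operators annihilate $\hat g$ and its curvature, and they commute with $\hat\nabla$. Hence
\[
g^{\alpha\beta}\hat\nabla_\alpha\hat\nabla_\beta u+2\Rc u=f,\qquad|f|\lesssim\rho|h|_K[h]_N .
\]
The bound follows as in \eqref{eq:F}, since the term with $N+2$ derivatives on a single factor has been kept on the left. We use the Lichnerowicz-type energy of \cite{ABWY} on the slices of constant $t$:
\[
\mathcal E[u]=\int_X-g^{00}|\p_tu|^2+g^{ij}\langle\nabla_iu,\nabla_ju\rangle-2\langle\Rc u,u\rangle .
\]
By lemma \ref{lem:coercive} and the smallness of $|h|$, we have $\mathcal E[u]\simeq\|[u]\|^2$. Pair the equation with $\p_tu$ and integrate by parts. Since $\p_t$ commutes with $\nabla$ and $\Rc$, no curvature error arises, and
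\[
\Big|\frac d{dt}\mathcal E[u]\Big|\lesssim\int_X|f||\p_tu|+|\hat\nabla h||\hat\nabla u|^2\lesssim\sup_X(\rho|h|_K)\,\|[h]_N\|^2 .
\]
Now \eqref{eq:init}, \eqref{eq:int} and \eqref{eq:recover} give $\|[h]_N\|_{L^\infty L^2}^2\lesssim\epsilon^2+\mathcal X^3$.

\emph{The second term.} Apply \eqref{eq:L1} to $\p_t^a\Omega^lh$ for $a+l\leq N-2$. By \eqref{eq:recover}, \eqref{eq:F} and \eqref{eq:int},
\begin{align*}
\|\rho^{-\sigma}[h]_{N-2}\|_{L^2L^2}&\lesssim\epsilon+\||F|_{N-1}\|_{L^1L^2}\\
&\lesssim\epsilon+\|\rho|h|_K\|_{L^1L^\infty}\|[h]_N\|_{L^\infty L^2}\lesssim\epsilon+\mathcal X^2 .
\end{align*}

\emph{The third term.} Apply \eqref{eq:L2} to $\p_t^aL^i\Omega^lh$ for $a+2i+l\leq N-5$. Use \eqref{eq:ell1} with $s=-\sigma$ and with $s=-1-\sigma$. By \eqref{eq:F} and \eqref{eq:low},
\begin{align*}
\|(\rho+t)\rho^{-1-\sigma}|h|_{N-6}\|_{L^2L^2}&\lesssim\epsilon+\|(\rho+t)|F|_{N-3}\|_{L^1L^2}\\
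&\lesssim\epsilon+\|(\rho+t)\rho^{1+\sigma}|h|_K\|_{L^2L^\infty}\|\rho^{-\sigma}[h]_{N-2}\|_{L^2L^2}\\
&\lesssim\epsilon+\mathcal X^2 .
\end{align*}

This proves \eqref{eq:boot}. By continuity $\mathcal X(T)\lesssim\epsilon$ for all $T$, and the solution is global. The second bound in \eqref{eq:concl} follows from \eqref{eq:int}. Applying \eqref{eq:sob} to the third term of $\mathcal X$ gives
\[
\|(\rho+t)\rho^{\frac{m-3}2-\sigma}|h|_{N-m-6}\|_{L^2L^\infty}\lesssim\epsilon .
\]
The Sobolev inequality in $t$ then gives the first bound.
\end{proof}

\subsection{Proof of Theorem \ref{thm:main}}
By propositions \ref{prop:Calabi} and \ref{prop:Stenzel}, theorem \ref{thm:reduced} applies to $X$. We may decrease $\delta$ so that $\sigma=\frac12+\delta$ satisfies \eqref{eq:sigma}. At $t=0$ set $h_{00}=h_{0i}=0$ and $h_{ij}=\gamma_{ij}-k_{ij}$, together with
\[
\p_th_{ij}=2\kappa_{ij},\qquad\p_th_{00}=-2\gamma^{ij}\kappa_{ij},\qquad\p_th_{0l}=\gamma^{ij}\big(\nabla_ih_{jl}-\tfrac12\nabla_lh_{ij}\big).
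\]
These values induce $(\gamma,\kappa)$ and satisfy \eqref{eq:gauge}. The $j$-th derivatives of the Killing fields are $O(\rho^{1-j})$. So \eqref{eq:small} implies \eqref{eq:data}, with $\epsilon$ replaced by a fixed multiple of itself. Theorem \ref{thm:reduced} and its time reverse give a solution of \eqref{eq:reduced} on $\R\times X$ that satisfies \eqref{eq:decay}.

Since $h$ is uniformly small, $t$ is a time function for $g$, and causal curves have bounded speed with respect to $k$. As $k$ is complete, every inextendible causal curve meets every slice of constant $t$. These slices are therefore Cauchy surfaces. By section \ref{sec:reduced}, $g$ is a vacuum metric in $\hat g$-wave gauge.

Finally, consider a future-directed causal geodesic, and let a dot denote the derivative in its affine parameter. The length of its tangent in the metric $dt^2+k$ is comparable to $\dot t$. Since $\hat\nabla dt=0$, the geodesic equation gives $|\ddot t|\lesssim|\hat\nabla h|\,\dot t^2$, that is,
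\[
\Big|\frac d{dt}\log\dot t\Big|\lesssim\sup_X|\hat\nabla h| .
\]
By \eqref{eq:concl}, $\dot t$ stays between two positive constants. As $t$ takes all real values along the geodesic, so does the affine parameter. \qed

\begin{remark}[Existence of data]\label{rem:data}
The smooth transverse traceless tensors supported in any given ball of $X$ form an infinite-dimensional space \cite{Delay}. Let $\kappa_0$ be a small multiple of one of them. The contraction principle solves
\[
-\frac{4(m-1)}{m-2}\Delta\psi=|\kappa_0|^2\psi^{-\frac{3m-2}{m-2}},\qquad\psi\to1\ \text{ at infinity},
\]
with $\psi-1$ small. Then $\gamma=\psi^{4/(m-2)}k$ and $\kappa=\psi^{-2}\kappa_0$ satisfy the constraints. Outside the ball $\psi$ is harmonic, so $\nabla^j(\psi-1)=O(\rho^{2-m-j})$. Since $m>4$, these data satisfy \eqref{eq:small}.
\end{remark}

\begin{thebibliography}{99}
\bibitem{ABWY} L. Andersson, P. Blue, Z. Wyatt and S.-T. Yau, \emph{Global stability of spacetimes with supersymmetric compactifications}, Anal. PDE 16 (2023), 2079--2107.
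\bibitem{AAG} Y. Angelopoulos, S. Aretakis and D. Gajic, \emph{Late-time asymptotics for the wave equation on spherically symmetric, stationary spacetimes}, Adv. Math. 323 (2018).
\bibitem{Besse} A. L. Besse, \emph{Einstein Manifolds}, Springer, 1987.
\bibitem{BCG} P. Bizo\'n, T. Chmaj and G. W. Gibbons, \emph{Nonlinear perturbations of the Kaluza-Klein monopole}, Phys. Rev. Lett. 96 (2006).
\bibitem{BCGP} P. Bizo\'n, T. Chmaj, G. W. Gibbons and C. N. Pope, \emph{Gravitational solitons and the squashed seven-sphere}, Class. Quantum Grav. 24 (2007); arXiv:hep-th/0701190.
\bibitem{BG} C. P. Boyer and K. Galicki, \emph{Sasakian Geometry}, Oxford University Press, 2008.
\bibitem{Calabi} E. Calabi, \emph{M\'etriques k\"ahl\'eriennes et fibr\'es holomorphes}, Ann. Sci. \'Ecole Norm. Sup. 12 (1979).
\bibitem{CB} Y. Choquet-Bruhat, \emph{General Relativity and the Einstein Equations}, Oxford University Press, 2009.
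\bibitem{CK} D. Christodoulou and S. Klainerman, \emph{The Global Nonlinear Stability of the Minkowski Space}, Princeton University Press, 1993.
\bibitem{CGLP1} M. Cveti\v c, G. W. Gibbons, H. L\"u and C. N. Pope, \emph{Hyper-K\"ahler Calabi metrics, $L^2$ harmonic forms, resolved M2-branes, and AdS$_4$/CFT$_3$ correspondence}, Nucl. Phys. B 617 (2001).
\bibitem{CGLP2} M. Cveti\v c, G. W. Gibbons, H. L\"u and C. N. Pope, \emph{Ricci-flat metrics, harmonic forms and brane resolutions}, Comm. Math. Phys. 232 (2003).
\bibitem{DHRT} M. Dafermos, G. Holzegel, I. Rodnianski and M. Taylor, \emph{Quasilinear wave equations on asymptotically flat spacetimes with applications to Kerr black holes}, arXiv:2212.14093.
\bibitem{DWW} X. Dai, X. Wang and G. Wei, \emph{On the stability of Riemannian manifold with parallel spinors}, Invent. Math. 161 (2005).
\bibitem{Delay} E. Delay, \emph{Smooth compactly supported solutions of some underdetermined elliptic PDE, with gluing applications}, Comm. Partial Differential Equations 37 (2012).
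\bibitem{DK} A. Deruelle and K. Kr\"oncke, \emph{Stability of ALE Ricci-flat manifolds under Ricci flow}, J. Geom. Anal. 31 (2021).
\bibitem{DX} H. Donnelly and F. Xavier, \emph{On the differential form spectrum of negatively curved Riemannian manifolds}, Amer. J. Math. 106 (1984).
\bibitem{ERS} F. C. Eperon, H. S. Reall and J. E. Santos, \emph{Instability of supersymmetric microstate geometries}, J. High Energy Phys. 10 (2016).
\bibitem{Gautam} O. Gautam, \emph{Semilinear wave equations on the Witten bubble spacetime}, arXiv:2609.06609.
\bibitem{HHM} T. Hausel, E. Hunsicker and R. Mazzeo, \emph{Hodge cohomology of gravitational instantons}, Duke Math. J. 122 (2004).
\bibitem{HSW} C. Huneau, A. Stingo and Z. Wyatt, \emph{The global stability of the Kaluza-Klein spacetime}, arXiv:2307.15267.
\bibitem{KSS} M. Keel, H. F. Smith and C. D. Sogge, \emph{Almost global existence for some semilinear wave equations}, J. Anal. Math. 87 (2002).
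\bibitem{LR} H. Lindblad and I. Rodnianski, \emph{The global stability of Minkowski space-time in harmonic gauge}, Ann. of Math. 171 (2010).
\bibitem{MS} J. Metcalfe and C. D. Sogge, \emph{Hyperbolic trapped rays and global existence of quasilinear wave equations}, Invent. Math. 159 (2005).
\bibitem{MST} J. Metcalfe, J. Sterbenz and D. Tataru, \emph{Local energy decay for scalar fields on time dependent non-trapping backgrounds}, Amer. J. Math. 142 (2020).
\bibitem{RT} I. Rodnianski and T. Tao, \emph{Effective limiting absorption principles, and applications}, Comm. Math. Phys. 333 (2015).
\bibitem{Stenzel} M. B. Stenzel, \emph{Ricci-flat metrics on the complexification of a compact rank one symmetric space}, Manuscripta Math. 80 (1993).
\bibitem{TW} C.-J. Tsai and M.-T. Wang, \emph{Mean curvature flows in manifolds of special holonomy}, J. Differential Geom. 108 (2018).
\bibitem{Wang} M. Y. Wang, \emph{Preserving parallel spinors under metric deformations}, Indiana Univ. Math. J. 40 (1991).
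\end{thebibliography}

\end{document}
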